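\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{MainTheorem}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Absolutely Continuous Models for $C^1$-Anosov]{Pesin's Entropy Formula and Absolutely Continuous Anosov $C^1$-Models of Ergodic Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

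\begin{abstract}
We prove that every ergodic transformation of finite positive entropy is isomorphic to an Anosov $C^1$-diffeomorphism of the two-torus with an absolutely continuous invariant probability. This solves, for positive entropy, the $C^1$ and absolutely continuous version of the smooth realization problem. The proof rests on a characterization of independent interest: an ergodic measure on a hyperbolic set in a torus satisfies Pesin's Entropy Formula in both directions of time if and only if arbitrarily small $C^1$-perturbations make it absolutely continuous.
\end{abstract}

\maketitle

{\footnotesize\noindent 2020 \emph{Math. Subj. Class.:} Primary 37C40, 37D20. Secondary 37A05, 37A35.}

\section{Introduction}

This paper determines which ergodic transformations arise from an Anosov $C^1$-diffeomorphism endowed with an absolutely continuous invariant probability. They are exactly those of finite positive entropy, and all of them already arise on the two-torus.

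The smooth realization problem, which goes back to von Neumann, asks whether every ergodic transformation of finite entropy is isomorphic to a diffeomorphism of a compact manifold preserving a measure equivalent to the volume (see \cite{FW,FK}). It has several versions, according to the regularity required of the map and of the measure. If the measure may be singular, or if the map need only be a homeomorphism, the answer is positive, by Lind and Thouvenot \cite{LT}; see also \cite{QS}. For $C^\infty$ maps with a smooth positive density, the method of Anosov and Katok \cite{AK} realizes many special systems, while the recent preprint \cite{OAI} constructs a system of zero entropy with no such model. We know of no earlier general realization theorem for diffeomorphisms with a nonsingular measure.

In the $C^{1+\alpha}$ category hyperbolicity is an obstacle to realization. An ergodic absolutely continuous measure without zero exponents is the product of a Bernoulli shift and a finite rotation \cite{Pesin,Led}. On surfaces this covers all the cases of positive entropy. Moreover, for $C^2$ diffeomorphisms, a hyperbolic measure is absolutely continuous exactly when it satisfies Pesin's Entropy Formula for the map and for its inverse \cite{Led,LY}.

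Much of this theory fails in the $C^1$ category. There are horseshoes of positive volume \cite{BowenFat}, Anosov foliations that are not absolutely continuous \cite{RY}, and conservative Anosov diffeomorphisms with no absolutely continuous invariant measure \cite{Kos}. The example closest to our subject is due to Quas \cite{Quas}: an expanding circle map that preserves Lebesgue measure and is ergodic but not weakly mixing. Ding, Gan and Tong \cite{DGT} recently extended the Ledrappier--Young characterization, under domination, to derivatives with a Dini modulus of continuity. They also showed that it fails for uniformly hyperbolic $C^1$ systems.

Nevertheless, Pesin's formula still says something about volume. Catsigeras, Cerminara and Enrich \cite{CCE} proved, for an ergodic measure $\mu$ of an Anosov $C^1$-diffeomorphism, that the gap in Ruelle's inequality equals the exponential rate of decay of the volume of the points whose statistics imitate $\mu$. Their tool is a Fubini decomposition along smooth pseudo-unstable foliations, after Ma\~n\'e \cite{Mane} and Sun and Tian \cite{ST}. So, if the gaps for the map and its inverse are small, little volume is missing at each scale. Our idea is to supply the missing volume by a perturbation.

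We perturb scale by scale, from coarse to fine, along the logarithmic gradient of the smoothed density of the measure. Each step lowers the gaps by a multiple of the Fisher information at that scale. The gaps cannot become negative, so the total Fisher information is small, and this forces absolute continuity. The limit map is only Lipschitz. But the Fubini argument of \cite{CCE} adapts to it and shows that the gaps have been exhausted. Hence we may stop at a finite scale and start again with a much smaller perturbation. Repeating this yields a $C^1$ limit.

Three ingredients have antecedents outside dynamics. Controlling a density by Fisher information summed over scales is familiar from de Bruijn's identity (see \cite{Barron}). The function $W_n$ in Lemma \ref{lemBudget} is modelled on the pathwise proofs of Doob's inequality \cite{ABPST}. Finally, when the measure does not move, Theorem \ref{thmKey} is a quantitative relative of the converse of Rademacher's theorem \cite{AM,DPR}. We do not use those results.

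\subsection{Definitions and Statement of the Results}

Let $\T^d=\R^d/\mathbb Z^d$, with $d\ge2$, and let $\Leb$ be its Lebesgue probability. We write $|\cdot|$ for the Euclidean norm of vectors and matrices. An \emph{ergodic transformation} is an invertible ergodic measure preserving map of a Lebesgue probability space.

\begin{Def}\textsc{(Hyperbolic set)}
Let $f\in\Diff^1(\T^d)$ and $L\ge1$. A compact invariant set $\Lambda$ is \emph{$L$-hyperbolic} if it has a continuous invariant splitting $E^u\oplus E^s$, of constant nonzero dimensions and with projections $P^u,P^s$, such that
$$|Df_x^{\pm1}|\le L,\qquad |Df_x^nP^s_x|,\ |Df_x^{-n}P^u_x|\le Le^{-n/L}\qquad\forall\,x\in\Lambda,\ n\ge0.$$
It is \emph{hyperbolic} if this holds for some $L$. If $\Lambda=\T^d$, then $f$ is \emph{Anosov}.
\end{Def}

\begin{Def}\textsc{(Defect and continuation of a measure)}
Let $\mu$ be an ergodic probability on a hyperbolic set $\Lambda$, with Lyapunov exponents $\chi_1,\dots,\chi_d$. Its \emph{defect} is
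$$\Delta(f,\mu):=\sum_{i=1}^d|\chi_i|-2h_\mu(f).$$
For $g$ near $f$, let $\pi_g:\Lambda\to\T^d$ be the embedding near the inclusion such that $g\circ\pi_g=\pi_g\circ f$ (see Lemma \ref{lemConj}). The \emph{continuation} of $\mu$ is $\mu_g:=(\pi_g)_*\mu$.
\end{Def}

The systems $(g,\mu_g)$ and $(f,\mu)$ are isomorphic. By Ruelle's inequality \cite{Ruelle}, $\Delta(f,\mu)\ge0$, with equality if and only if $\mu$ satisfies Pesin's Entropy Formula for both $f$ and $f^{-1}$.

\begin{Def}\label{defKernel}\textsc{(Density at scale $n$)}
Let $k$ be the probability density on $\R^d$ proportional to $\exp(-\sqrt{1+|y|^2})$. For $n\ge0$ put
$$r_n:=10^{-n},\qquad k_n(y):=r_n^{-d}k(y/r_n),\qquad K_n:=k_n*k_{n+1}*k_{n+2}*\cdots.$$
The \emph{density at scale $n$} of a measure $\mu$ on $\T^d$ is the function $K_n*\mu$, where the kernel is periodized.
\end{Def}

Our main result is the following.

\begin{MainTheorem}\label{thmReal}
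Let $T$ be an ergodic transformation with entropy $0<h<\infty$, and let $d\ge2$.

\noindent\textsc{a)} There are an Anosov diffeomorphism $g\in\Diff^1(\T^d)$ and a $g$-invariant probability $\rho\Leb$ such that $(g,\rho\Leb)$ is isomorphic to $T$.

\noindent\textsc{b)} If $f$ is any volume preserving Anosov $C^2$-diffeomorphism of $\T^d$ such that $h_{\Leb}(f)=h<h_{\rm top}(f)$, then $g$ can be taken arbitrarily $C^1$-close to $f$, with $\rho$ arbitrarily $L^1$-close to $1$.

\noindent\textsc{c)} Every compact manifold of dimension $d$ has a $C^1$-diffeomorphism with an absolutely continuous invariant probability, carried by a horseshoe, that is isomorphic to $T$.
\end{MainTheorem}

\begin{Rem}
Both conditions on $h$ are necessary for such models: finiteness by Ruelle's inequality, and positivity by Theorem \ref{thmNec} below. The class $C^1$ cannot be replaced by $C^{1+\alpha}$, by the Bernoulli theorem recalled above. On the other hand, we do \emph{not} prove that the measure can be taken equivalent to $\Leb$. In part \textsc{b)} the density may vanish on a set of small positive volume. So the versions of the problem that require an equivalent or a smooth measure are not settled here.
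\end{Rem}

\begin{Cor}
Every ergodic transformation of zero entropy is the Pinsker factor of an ergodic absolutely continuous measure of an Anosov $C^1$-diffeomorphism of $\T^2$. There is also such a measure that is Kolmogorov but not Bernoulli.
\end{Cor}
\begin{proof}
Apply Theorem \ref{thmReal} to the product of the given transformation with a Bernoulli shift, and to Ornstein's example \cite{Orn}.
\end{proof}

The method also gives a $C^1$ substitute for Ledrappier's characterization of absolute continuity.

\begin{MainTheorem}\label{thmChar}
Let $\mu$ be an ergodic probability on a hyperbolic set of $f\in\Diff^1(\T^d)$. Then $\mu$ satisfies Pesin's Entropy Formula for $f$ and $f^{-1}$ if and only if every $C^1$-neighborhood of $f$ contains a diffeomorphism $g$ with $\mu_g\ll\Leb$.
\end{MainTheorem}

Both theorems depend on the following quantitative statement.

\begin{MainTheorem}\label{thmQuant}
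Given $d$, $L$ and $\epsilon>0$, there is $\delta>0$ with the following property. For every $L$-hyperbolic set $\Lambda$ of a map $f\in\Diff^1(\T^d)$ there is $n_*$ such that, for all $n\ge n_*$ and every ergodic probability $\mu$ on $\Lambda$ with $\Delta(f,\mu)<\delta$, some $g\in\Diff^1(\T^d)$ satisfies:

\noindent\textsc{a)} $\|g-f\|_{C^1}\le\epsilon$, and $g=f$ outside the $\epsilon$-neighborhood of $\Lambda$;

\noindent\textsc{b)} $\mu_g=\rho\Leb$, with $\|\rho-K_n*\mu\|_{L^1}\le\epsilon$.
\end{MainTheorem}

\subsection{Organization of the paper}
Section \ref{secCont} estimates how a measure and its exponents move under perturbation. Section \ref{secNec} proves that zero defect is necessary in Theorem \ref{thmChar}, by an argument that also covers Lipschitz maps. Section \ref{secSuf} constructs the perturbations and ends the proofs of Theorems \ref{thmChar} and \ref{thmQuant}. Section \ref{secReal} deduces Theorem \ref{thmReal}.

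\section{Properties of the continuation of a measure}\label{secCont}

Fix $f$, an $L$-hyperbolic set $\Lambda$ and an ergodic probability $\mu$ on $\Lambda$. Put $A_0:=Df|_\Lambda$. Unless stated otherwise, $C$ denotes constants depending only on $d$ and $L$. The number $\epsilon_0\in(0,1/2)$ is small enough in terms of $d$ and $L$.

We recall the usual cone construction. Use the norm $\sum_{n\ge0}|Df^n\xi|$ on $E^s$, the norm $\sum_{n\ge0}|Df^{-n}\xi|$ on $E^u$, and their maximum on the sum. These adapted norms $\|\cdot\|$ are comparable to $|\cdot|$ up to a factor $C$. Let $\mathcal C^u_x:=\{\xi:\|P^s_x\xi\|\le\|P^u_x\xi\|\}$, and define $\mathcal C^s_x$ symmetrically. There is $\kappa=\kappa(d,L)<1$ such that every matrix within $2\epsilon_0$ of $A_0(x)$ maps $\mathcal C^u_x$ into the unstable cone of aperture $\kappa$ at $f(x)$, and expands its vectors by at least $\kappa^{-1}$. Its inverse does the same to the stable cones.

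Call a measurable matrix function $A$ on $\Lambda$ an \emph{admissible cocycle} if $|A-A_0|\le2\epsilon_0$ almost everywhere. Such a cocycle has an invariant splitting $E^u_A\oplus E^s_A$ inside the narrower cones, with projections $P^u_A,P^s_A$ bounded by $C$. Define
$$\lambda^{u}(A):=\int\log\big|\det A|_{E^u_A}\big|\,d\mu,\qquad \lambda^{s}(A):=\int\log\big|\det A|_{E^s_A}\big|\,d\mu,$$
$$\Delta(A):=\lambda^u(A)-\lambda^s(A)-2h_\mu(f),\qquad J_A:=P^u_A-P^s_A.$$
Thus $\Delta(A_0)=\Delta(f,\mu)$ and $J_A^2=I$.

Choose $0<t_0<1/(10L)$, independent of $\mu$, such that $|Df_z-Df_x|\le\epsilon_0$ whenever $x\in\Lambda$ and $\dist(z,x)\le t_0$. Let $\mathcal N$ be the closed $t_0$-neighborhood of $\Lambda$. For Lipschitz maps $\varphi:\T^d\to\R^d$ put
$$\|\varphi\|_*:=\max\{\operatorname{ess\,sup}|D\varphi|,\ t_0^{-1}\sup|\varphi|\},\qquad \U:=\{f+\varphi:\|\varphi\|_*\le\epsilon_0\}.$$
The set $\U$ is closed under uniform limits. If $g\in\U$, $x\in\Lambda$ and $z,z'\in B(x,t_0)$, then
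\begin{equation}\label{eqLin}
|g(z)-g(z')-A_0(x)(z-z')|\le2\epsilon_0|z-z'|.
\end{equation}

Let $\U^1$ consist of the $C^1$ maps in $\U$ that equal $f$ outside $\mathcal N$. They are local diffeomorphisms homotopic to $f$, hence diffeomorphisms, and their inverses have a common Lipschitz constant. Therefore their uniform limits are bi-Lipschitz homeomorphisms.

\begin{Lem}\label{lemConj}
For each $g\in\U$ there is a unique continuous $\pi_g:\Lambda\to\T^d$, within $t_0/4$ of the inclusion, such that $g\circ\pi_g=\pi_g\circ f$. It is injective. For $g,g'\in\U$, both in the supremum norm and in the norm of $L^2(\mu)$,
$$\|\pi_{g'}-\pi_g\|\le C\,\|(g'-g)\circ\pi_g\|.$$
\end{Lem}
\begin{proof}
The operator $\mathcal L\xi:=\xi\circ f-A_0\xi$ is inverted by a geometric series on each of $E^s$ and $E^u$. Since $\mu$ is invariant, $\|\mathcal L^{-1}\|\le C$ in both norms. With $\pi_g(x)=x+\xi(x)$, the conjugacy equation reads
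$$\mathcal L\xi=R_g(\xi),\qquad R_g(\xi)(x):=g(x+\xi(x))-f(x)-A_0(x)\xi(x).$$
We have $|R_g(0)|\le\epsilon_0t_0$, and $R_g$ is pointwise $2\epsilon_0$-Lipschitz by \eqref{eqLin}. The contraction principle gives existence and uniqueness. The inequality follows from
$$\mathcal L(\xi'-\xi)=R_{g'}(\xi')-R_{g'}(\xi)+(g'-g)\circ\pi_g.$$
If $\pi_g(x)=\pi_g(x')$, the full $f$-orbits of $x$ and $x'$ stay within $t_0/2$ of each other. By \eqref{eqLin} and the expansion in the cones, $x=x'$.
\end{proof}

For $g\in\U^1$ the cocycle $Dg\circ\pi_g$ is admissible, and Ruelle's inequality for $g$ and $g^{-1}$ gives
\begin{equation}\label{eqRuelle}
\Delta(Dg\circ\pi_g)\ge0.
\end{equation}

\begin{Lem}\label{lemVar}
For admissible cocycles $A$ and $A'$,
$$\Big|\Delta(A')-\Delta(A)-\int\tr\big(J_AA^{-1}(A'-A)\big)\,d\mu\Big|\le C\int|A'-A|^2\,d\mu.$$
\end{Lem}
\begin{proof}
Write $A'=A(I+\Theta)$, so that $|\Theta|\le C|A'-A|\le C\epsilon_0$. In the splitting of $A$, write $A=A_u\oplus A_s$ and decompose $\Theta$ into blocks. The space $E^u_{A'}$ is the graph of a map $\Gamma:E^u_A\to E^s_A$ bounded by $C$. Its invariance means that
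$$\Gamma\circ f=A_s\big(\Theta_{su}+(I+\Theta_{ss})\Gamma\big)\big(I+\Theta_{uu}+\Theta_{us}\Gamma\big)^{-1}A_u^{-1}.$$
In the adapted norms this gives
$$\|\Gamma\circ f\|\le\kappa^2(1+C\epsilon_0)\|\Gamma\|+C|\Theta|\le\kappa\|\Gamma\|+C|\Theta|.$$
Since $\mu$ is invariant, $\|\Gamma\|_{L^2}\le C\|\Theta\|_{L^2}$. The graph parametrization is a bounded conjugacy between $A'|_{E^u_{A'}}$ and $A_u(I+\Theta_{uu}+\Theta_{us}\Gamma)$. Hence
$$\lambda^u(A')-\lambda^u(A)=\int\log\det(I+\Theta_{uu}+\Theta_{us}\Gamma)\,d\mu=\int\tr(P^u_A\Theta)\,d\mu+O(\|\Theta\|_{L^2}^2).$$
The backward graph transform gives the same formula for $\lambda^s$, with $P^s_A$. Subtract the two formulas.
\end{proof}

\section{Necessary condition for absolute continuity}\label{secNec}

In this section we adapt the Fubini argument of \cite{Mane,ST,CCE} to Lipschitz maps. The pseudo-unstable leaves are parallel planes. The area formula replaces the estimates that use continuity of the derivative.

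\begin{Thm}\label{thmNec}
Let $G\in\U$ be a bi-Lipschitz homeomorphism with $\mu_G\ll\Leb$. Then $A:=DG\circ\pi_G$ is an admissible cocycle, and $h_\mu(f)\ge\lambda^u(A)=-\lambda^s(A)$. In particular, $\Delta(A)\le0$.
\end{Thm}
\begin{proof}
By Rademacher's theorem $A$ is defined $\mu$-a.e., and it is admissible by the definition of $\U$. Let $\rho$ be the density of $\mu_G$. Invariance gives
$$\log|\det DG^N|=\log\rho-\log\rho\circ G^N\qquad\mu_G\text{-a.e.}$$
After division by $N$, the right side tends to $0$ in measure. So $\lambda^u(A)+\lambda^s(A)=0$.

Fix $\eta>0$. By Birkhoff's theorem there are $R>0$ and a Borel set $Y\subset\Lambda$, with $\mu(Y)>3/4$, such that for all $x'\in Y$ the map $G$ is differentiable along the orbit of $\pi_G(x')$, and
$$\rho(\pi_G(x'))\le R,\qquad \big|\det A^N(x')|_{E^u_A}\big|\ge R^{-1}e^{N(\lambda^u(A)-\eta)}\quad\forall\,N\ge0.$$
Let $t<t_0/4$ be so small that $E^u_x\subset\mathcal C^u_{x'}$ whenever $x,x'\in\Lambda$ and $\dist(x,x')\le t$. Given $x\in\Lambda$, consider the dynamical ball
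$$V:=\{x'\in\Lambda:\dist(f^j(x'),f^j(x))\le t\ \text{ for }0\le j\le N\}$$
and the set $Z:=\pi_G(V\cap Y)$. Then $G^j(Z)\subset B(f^j(x),t_0)$ for $0\le j\le N$.

Foliate $B(x,t_0)$ by the planes $\Pi$ parallel to $E^u_x$. By \eqref{eqLin}, the difference of any two points of $G^N(Z\cap\Pi)$ lies in $\mathcal C^u_{f^N(x)}$. So this set is a Lipschitz graph over a bounded subset of $E^u_{f^N(x)}$, and its Hausdorff measure of dimension $\dim E^u$ is at most $C$.

At a point $\pi_G(x')\in Z$, the Jacobian of $G^N$ along $\Pi$ is at least $C^{-1}|\det A^N(x')|_{E^u_A}|$. Indeed, $P^u_A$ is bounded, commutes with the cocycle, and has a bounded inverse on any plane of that dimension contained in $\mathcal C^u_{x'}$. The area formula on each plane, followed by Fubini's theorem, now gives
$$\mu(V\cap Y)=\mu_G(Z)\le R\Leb(Z)\le CR^2e^{-N(\lambda^u(A)-\eta)}.$$
Consequently, at least $(4CR^2)^{-1}e^{N(\lambda^u(A)-\eta)}$ such dynamical balls are needed to cover a set of measure $1/2$. By Katok's formula \cite[Theorem 1.1]{Katok}, the exponential growth rate of this covering number tends to $h_\mu(f)$ as $t\to0$. Hence $h_\mu(f)\ge\lambda^u(A)-\eta$, and $\eta$ is arbitrary.
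\end{proof}

\noindent\textsc{Theorem \ref{thmChar}, necessary condition:} \emph{If $g_j\to f$ in $\Diff^1(\T^d)$ and $\mu_{g_j}\ll\Leb$ for all $j$, then $\Delta(f,\mu)=0$.}

\begin{proof}
For large $j$ we have $g_j\in\U$, so $\Delta(Dg_j\circ\pi_{g_j})\le0$ by Theorem \ref{thmNec}. These cocycles converge uniformly to $A_0$. Lemma \ref{lemVar} gives $\Delta(f,\mu)\le0$, and Ruelle's inequality gives equality.
\end{proof}

\section{Sufficient condition for absolute continuity}\label{secSuf}

The core of the construction involves no dynamics, so we state it for random points. In the application, hypothesis \eqref{H1} will come from Lemma \ref{lemConj}, and hypothesis \eqref{H2} from Ruelle's inequality. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

\begin{Thm}\label{thmKey}
Given $d$ and $C_0\ge1$, there are $\beta_0,C_1>0$ with the following property. Let $0<\beta\le\beta_0$ and $n_0\ge0$. Let $\V$ be the set of $C^\infty$ vector fields $v$ on $\T^d$ with $\sup|Dv|\le\beta$ and $\sup|v|\le\beta r_{n_0}$. Let $(H_v)_{v\in\V}$ be random points of $\T^d$, defined on one probability space, such that for all $v,v'\in\V$
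\begin{gather}
\|\dist(H_{v'},H_v)\|_p\le C_0\|(v'-v)(H_v)\|_p\qquad(p=2,\infty),\label{H1}\\
\E\big[\dv v(H_v)+C_0|Dv(H_v)|^2\big]\ge-\beta^4.\label{H2}
\end{gather}
Then there are fields $v_n\in\V$, $n\ge n_0$, with $v_{n_0}=0$ and converging uniformly to a field $v_\infty$, such that the points $H_n:=H_{v_n}$ satisfy:

\noindent\textsc{a)} $H_n$ converges to a random point $H_\infty$, and $\dist(H_n,H_\infty)\le r_n$ almost surely.

\noindent\textsc{b)} $\|K_n*\law(H_n)-K_{n_0}*\law(H_{n_0})\|_{L^1}\le C_1\sqrt\beta$ for all $n\ge n_0$.

\noindent\textsc{c)} Both $r_n^{-1}|v_\infty-v_n|(H_\infty)$ and the oscillation of $Dv_n$ on $B(H_n,2r_n)$ tend to $0$ in $L^2$.
\end{Thm}

Until this theorem is proved, the constants $C$ depend only on $d$ and $C_0$, and $\beta_0$ is small in terms of them. We put $\gamma:=\beta^2$.

\subsection{Construction of the vector fields}

The kernels of Definition \ref{defKernel} are positive and even. They satisfy $K_n=k_n*K_{n+1}$ and $K_n(y)=r_n^{-d}K_0(y/r_n)$. Moreover,
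\begin{equation}\label{eqKernel}
r_n|\nabla K_n|\le K_n,\qquad r_n^2|D^2K_n|\le CK_n,\qquad\int e^{|y|/2}K_0(y)\,dy<\infty.
\end{equation}
The first two bounds hold for $k_n$ and are preserved by convolution with a probability. For the third, Jensen's inequality bounds the integral by $\prod_{j\ge0}(\int e^{|y|/2}k\,dy)^{r_j}$. Fix also a smooth probability density $\eta$ supported in the unit ball, and let $\eta_n(y):=r_n^{-d}\eta(y/r_n)$.

Start with $v_{n_0}=0$. Given $v_{n_0},\dots,v_n\in\V$, define on $\T^d$ the functions
$$m_n:=\max_{n_0\le j\le n}|Dv_j|,\qquad p_n:=\min\{1,\ (2-4m_n/\beta)_+\},\qquad\psi_n:=\eta_n*p_n.$$
Thus $p_n$ is nonincreasing in $n$. It equals $1$ where $m_n\le\beta/4$ and vanishes where $m_n\ge\beta/2$. Its role is to stop the construction wherever the derivative has become large.

Let $\nu_n$ be the measure $p_n^2\law(H_n)$, and set
$$\sigma_n:=K_n*\nu_n,\qquad b_n:=r_n\frac{\nabla\sigma_n}{\sigma_n},\qquad I_n:=\int|b_n|^2\sigma_n\,d\Leb,\qquad S_N:=\sum_{n=n_0}^NI_n,$$
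with $b_n:=0$ if $\nu_n=0$. The number $I_n$ is the Fisher information at scale $n$. The next field is
\begin{equation}\label{eqDef}
v_{n+1}:=v_n+w_n,\qquad w_n:=\gamma\,r_n\,\psi_n^2\,(K_n*b_n).
\end{equation}

Put $q_n:=K_n*|b_n|$. By \eqref{eqKernel} we have $|b_n|\le1$, hence $q_n\le1$. From \eqref{eqKernel} and Jensen's inequality we also get, for $0\le i\le2$,
\begin{equation}\label{eqq}
r_n^i|D^i(K_n*b_n)|\le Cq_n,\qquad q_n(z+r_ny)\le e^{|y|}q_n(z),\qquad\|(p_nq_n)(H_n)\|_2^2\le I_n.
\end{equation}

Let us check that $v_{n+1}\in\V$. We have $r_j^{i-1}|D^iw_j|\le C\gamma$ for $i\le2$ and $j\le n$. Therefore $|v_{n+1}|\le C\gamma r_{n_0}\le\beta r_{n_0}$ and $|D^2v_n|\le C\gamma/r_n$. Where $\psi_n=0$ we have $Dv_{n+1}=Dv_n$. If $\psi_n(z)\ne0$, then $|Dv_n(z')|<\beta/2$ at some $z'$ within $r_n$ of $z$, so $|Dv_{n+1}(z)|\le\beta/2+C\gamma\le\beta$.

So the recursion is well defined, and $v_n$ converges uniformly. By \eqref{H1}, almost surely $\dist(H_{n+1},H_n)\le C\gamma r_n\le r_n/2$. Hence
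\begin{equation}\label{eqMove}
\dist(H_n,H_j)\le r_j\qquad\text{for }n_0\le j\le n\le\infty.
\end{equation}
This proves part \textsc{a)} of Theorem \ref{thmKey}.

\subsection{Technical Lemmas}

We measure the local size of $w_n$, and that of its predecessors, by
$$a_n(z):=\sup_{y\in\R^d}\ \max_{0\le i\le2}\ e^{-2|y|}r_n^{i-1}|D^iw_n(z+r_ny)|,\qquad\omega_n:=\sum_{n_0\le j<n}10^{j-n}a_j.$$
By definition, $a_n(z+r_ny)\le e^{2|y|}a_n(z)$. Let $\theta(y):=|y|e^{|y|/5}$. Integrating $D^2w_i$ along a segment for each $i<n$, and using $r_n/r_i\le1/10$, we obtain
\begin{equation}\label{eqOsc}
|Dv_j(z+r_ny)-Dv_j(z)|\le\theta(y)\,\omega_n(z)\qquad(n_0\le j\le n).
\end{equation}
The same bound holds for $m_n$. It holds for $p_n$ with an extra factor $4/\beta$. In particular,
\begin{equation}\label{eqPsi}
|\psi_n-p_n|+r_n|\nabla\psi_n|\le C\omega_n/\beta.
\end{equation}
All the errors below will be bounded in terms of the numbers
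$$\bar a_n:=\|a_n(H_n)\|_2,\qquad\bar\omega_n:=\|\omega_n(H_n)\|_2,\qquad c_n:=\sqrt{I_n}+(\bar a_n+\bar\omega_n)/\gamma.$$

\begin{Lem}\label{lemSize}
\textsc{a)} $\sum_{n=n_0}^Nc_n^2\le CS_N$ for all $N\ge n_0$.

\noindent\textsc{b)} $\|\dist(H_{n+1},H_n)\|_2\le C\gamma r_nc_n$.

\noindent\textsc{c)} If $j\in\{n,n+1\}$ and $F(z)$ is an $\ell$-Lipschitz function of the pair $(Dv_j(z),m_j(z))$, then $\E|F(H_{n+1})-F(H_n)|\le C\ell\gamma^2c_n^2$.
\end{Lem}
\begin{proof}
For $i\le2$, the quantity $r_n^i|D^i(\psi_n^2)(z+r_ny)|$ is at most $C$ times the supremum of $p_n$ on $B(z+r_ny,r_n)$. By \eqref{eqOsc} for $p_n$, it is therefore at most $Ce^{|y|}(p_n+\omega_n/\beta)(z)$. Together with \eqref{eqq} and $q_n\le1$, this gives $a_n\le C\gamma(p_nq_n+\omega_n/\beta)$. Using also \eqref{eqMove}, we find
$$\bar a_n\le C\gamma\sqrt{I_n}+C\beta\bar\omega_n,\qquad\bar\omega_n\le e^2\sum_{n_0\le j<n}10^{j-n}\bar a_j.$$
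Take $\ell^2$ norms over $n_0\le n\le N$. The second inequality gives $\|\bar\omega\|_{\ell^2}\le C\|\bar a\|_{\ell^2}$. For small $\beta$, the first then gives $\|\bar a\|_{\ell^2}\le C\gamma\sqrt{S_N}$. This proves \textsc{a)}.

Part \textsc{b)} follows from \eqref{H1}, since $|w_n|\le r_na_n$. For $|y|\le1$, inequality \eqref{eqOsc} and the definition of $a_n$ give
$$|F(z+r_ny)-F(z)|\le C\ell\,|y|\,(\omega_n+a_n)(z).$$
So \textsc{c)} follows from \textsc{b)} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{Lem}\label{lemDrift}
Let $Q$ be a matrix field on $\T^d$ such that $|Q|\le Q_*$ and $|Q(z+r_ny)-Q(z)|\le\ell\,\theta(y)\,\omega_n(z)$ for all $z,y$. Then
$$\Big|\E\langle Q,Dw_n\rangle(H_n)+\gamma\int\langle Q,b_n\otimes b_n\rangle\,\sigma_n\,d\Leb\Big|\le C(Q_*\beta+\ell\gamma)\,\gamma c_n^2.$$
\end{Lem}
\begin{proof}
By \eqref{eqDef}, \eqref{eqq} and \eqref{eqPsi},
$$Dw_n=\gamma p_n^2\,r_nD(K_n*b_n)+R,\qquad|R|\le C\gamma q_n\big(p_n\omega_n/\beta+\omega_n^2/\beta^2\big).$$
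Since $\bar\omega_n/\beta\le\beta c_n$, we get $\E|R(H_n)|\le C\beta\gamma c_n^2$. The main term contributes
$$\gamma\iint\big\langle Q(z),\,b_n(z')\otimes r_n\nabla K_n(z-z')\big\rangle\,dz'\,d\nu_n(z).$$
Replace $Q(z)$ by $Q(z')$. By \eqref{eqKernel} and the Cauchy--Schwarz inequality, the error is at most
$$\gamma\sqrt{I_n}\ \ell\,\bar\omega_n\Big(\int\theta^2K_0\,dy\Big)^{1/2}\le C\ell\gamma^2c_n^2.$$
Finally integrate in $z$ first. Since the periodized kernel is even,
$$\int r_n\nabla K_n(z-z')\,d\nu_n(z)=-r_n\nabla\sigma_n(z')=-b_n(z')\sigma_n(z').\qedhere$$
\end{proof}

\begin{Lem}\label{lemBudget}
We have $\sum_{n\ge n_0}c_n^2\le C\beta^2$. Moreover, $\E[1-p_n^2(H_n)]\le C\beta^3$ for all $n\ge n_0$.
\end{Lem}
\begin{proof}
Apply Lemma \ref{lemDrift} with $Q=I$, and Lemma \ref{lemSize} \textsc{c)} with $F=\dv v_{n+1}$. We get
$$\E\dv v_{n+1}(H_{n+1})-\E\dv v_n(H_n)\le-\gamma I_n+C\beta\gamma c_n^2.$$
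Summing, and using Lemma \ref{lemSize} \textsc{a)},
\begin{equation}\label{eqDiv}
\E\dv v_{N+1}(H_{N+1})\le-(1-C\beta)\gamma S_N.
\end{equation}

To control the derivative together with its running maximum, define
$$U_n:=m_n^2-|Dv_n|^2\in[0,\beta^2],\qquad W_n:=|Dv_n|^2+\beta^{-2}U_n^2.$$
Let $X:=|Dv_{n+1}|^2-|Dv_n|^2=2\langle Dv_n,Dw_n\rangle+|Dw_n|^2$. Then $|X|\le2\beta|Dw_n|$ and $U_{n+1}=(U_n-X)_+$. So, at every point,
$$W_{n+1}\le W_n+(1-2\beta^{-2}U_n)X+\beta^{-2}X^2\le W_n+\langle Q_n,Dw_n\rangle+5a_n^2,$$
where $Q_n:=2(1-2\beta^{-2}U_n)Dv_n$. We have $|Q_n|\le2\beta$. As functions of $(Dv_n,m_n)$, the field $Q_n$ is $C$-Lipschitz and $W_n$ is $C\beta$-Lipschitz. By \eqref{eqOsc}, Lemma \ref{lemDrift} applies to $Q_n$. Using also Lemma \ref{lemSize} \textsc{c)} for $W_{n+1}$, we get
$$\E W_{n+1}(H_{n+1})-\E W_n(H_n)\le C\beta\gamma c_n^2.$$
Since $W_{n_0}=0$, it follows that
\begin{equation}\label{eqW}
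\E W_{N+1}(H_{N+1})\le C\beta\gamma S_N.
\end{equation}

Insert \eqref{eqDiv} and \eqref{eqW} into \eqref{H2} for $v=v_{N+1}$. This gives $(1-C\beta)\gamma S_N\le\beta^4$. So $S_N\le2\beta^2$ for all $N$, and the first assertion follows from Lemma \ref{lemSize} \textsc{a)}.

Now \eqref{eqW} gives $\E W_n(H_n)\le C\beta^5$. Where $p_n<1$ we have $|Dv_n|^2+U_n>\beta^2/16$, and hence $W_n\ge\beta^2/1024$. The second assertion follows from Markov's inequality.
\end{proof}

In particular $\nu_n\ne0$, so every $\sigma_n$ is strictly positive.

\begin{Lem}\label{lemL1}
$\|\sigma_N-\sigma_{n_0}\|_{L^1}\le C\sqrt\beta$ for all $N\ge n_0$.
\end{Lem}
\begin{proof}
Put $\tau:=\sigma_{n_0}$ and $\zeta_n:=r_n/r_{n_0}$, so that $r_n|\nabla\log\tau|\le\zeta_n$. For a positive function $\sigma$ on $\T^d$ define
$$\mathcal D(\sigma):=\int\frac{(\sigma-\tau)^2}{\sigma+\tau}\,d\Leb,\qquad\phi_\sigma:=1-\frac{4}{(1+\sigma/\tau)^2}.$$
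The integrand is convex in $\sigma$, with derivative $\phi_\sigma$. Therefore
\begin{equation}\label{eqConvex}
\mathcal D(\sigma)-\mathcal D(\hat\sigma)\le\int\phi_\sigma\,(\sigma-\hat\sigma)\,d\Leb.
\end{equation}
Note that $|\phi_\sigma|\le3$, and that $\phi_\sigma$ is a $2$-Lipschitz function of $\log(\sigma/\tau)$. We pass from $\sigma_n$ to $\sigma_{n+1}$ through the function
$$\sigma':=K_n*\nu_{n+1}=k_n*\sigma_{n+1}.$$

\emph{Change of scale.} Write $\sigma=\sigma_{n+1}$ and $z'=z+r_ny$. By \eqref{eqConvex} and the symmetry of $k$,
$$\mathcal D(\sigma)-\mathcal D(\sigma')\le\frac12\iint\big(\phi_\sigma(z)-\phi_\sigma(z')\big)\big(\sigma(z)-\sigma(z')\big)\,k(y)\,dz\,dy.$$
Here
$$|\phi_\sigma(z)-\phi_\sigma(z')|\le C\min\{1,|\log(\sigma(z)/\sigma(z'))|\}+2\zeta_n|y|.$$
For $s,t>0$ one has $\min\{1,|\log(s/t)|\}\,|s-t|\le C(\sqrt s-\sqrt t)^2$. Also, a translation by $r_ny$ changes a smooth function, in $L^1$ or in $L^2$, by at most $r_n|y|$ times the corresponding norm of its gradient. Hence
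\begin{equation}\label{eqScale}
\begin{aligned}
\mathcal D(\sigma_{n+1})-\mathcal D(\sigma')&\le Cr_n^2\int|\nabla\sqrt\sigma|^2\,d\Leb+C\zeta_nr_n\int|\nabla\sigma|\,d\Leb\\
&\le Cc_{n+1}^2+C\zeta_nc_{n+1}.
\end{aligned}
\end{equation}

\emph{Change of measure.} Put $\Phi:=K_n*\phi_{\sigma'}$ and $P_n:=p_n^2(H_n)$. By \eqref{eqConvex},
\begin{align*}
\mathcal D(\sigma')-\mathcal D(\sigma_n)&\le\E\big[P_{n+1}\Phi(H_{n+1})-P_n\Phi(H_n)\big]\\
&\le3\,\E|P_{n+1}-P_n|+\E\big[P_{n+1}|\Phi(H_{n+1})-\Phi(H_n)|\big].
\end{align*}
By \eqref{eqKernel} and \eqref{eqMove}, on the segment from $H_n$ to $H_{n+1}$ we have $|\nabla\Phi|\le e\,(K_n*|\nabla\phi_{\sigma'}|)(H_{n+1})$. By Lemma \ref{lemSize} \textsc{b)} and the inequalities of Cauchy--Schwarz and Jensen, the last expectation is at most
$$C\gamma c_n\Big(\int r_n^2|\nabla\phi_{\sigma'}|^2\sigma'\,d\Leb\Big)^{1/2}.$$
Now $r_n|\nabla\phi_{\sigma'}|\le2r_n|\nabla\sigma'|/\sigma'+2\zeta_n$. Moreover $|\nabla\sigma'|^2/\sigma'\le k_n*(|\nabla\sigma_{n+1}|^2/\sigma_{n+1})$, again by Cauchy--Schwarz. So
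\begin{equation}\label{eqMeasure}
\mathcal D(\sigma')-\mathcal D(\sigma_n)\le3\,\E|P_{n+1}-P_n|+C\gamma c_n(c_{n+1}+\zeta_n).
\end{equation}

\emph{Summation.} Since $p_{n+1}\le p_n$, Lemma \ref{lemSize} \textsc{c)} with $\ell=8/\beta$ gives
$$\E(P_{n+1}-P_n)_+\le\E|p_n^2(H_{n+1})-p_n^2(H_n)|\le C\beta^3c_n^2.$$
As $P_{n_0}=1$, Lemma \ref{lemBudget} yields
$$\sum_{n<N}\E|P_{n+1}-P_n|=\E(1-P_N)+2\sum_{n<N}\E(P_{n+1}-P_n)_+\le C\beta^3.$$
Add \eqref{eqScale} and \eqref{eqMeasure} over $n_0\le n<N$. Since $\sum c_n^2\le C\beta^2$ and $\sum\zeta_n^2\le2$, we obtain $\mathcal D(\sigma_N)\le C\beta$. Finally, $\|\sigma_N-\tau\|_{L^1}^2\le2\mathcal D(\sigma_N)$ by Cauchy--Schwarz.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmKey}]
The $L^1$ distance between $K_n*\law(H_n)$ and $\sigma_n$ equals $\E[1-p_n^2(H_n)]$. So part \textsc{b)} follows from Lemmas \ref{lemBudget} and \ref{lemL1}.

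Lemma \ref{lemBudget} also shows that $\bar a_n\to0$ and $\bar\omega_n\to0$. By \eqref{eqMove},
$$\big\|r_n^{-1}|v_\infty-v_n|(H_\infty)\big\|_2\le e^2\sum_{j\ge n}10^{n-j}\bar a_j\to0.$$
By \eqref{eqOsc}, the oscillation of $Dv_n$ on $B(H_n,2r_n)$ is at most $C\omega_n(H_n)$. This proves part \textsc{c)}.
\end{proof}

\subsection{End of the proofs of Theorems \ref{thmChar} and \ref{thmQuant}}

We return to the setting and constants of Section \ref{secCont}. The derivatives $Dv_n$ need not converge uniformly, so we shall interrupt the construction and start it again with a smaller $\beta$. The next definition records what is needed to do so.

\begin{Def}\textsc{(Resolved sequence)}
A uniformly convergent sequence $g_n\in\U^1$, defined for all large $n$, is \emph{resolved} if there is an admissible cocycle $A$, called its \emph{limit cocycle}, such that
$$\lim_{n\to\infty}\int\sup_{|y|\le r_n}\big|Dg_n(\pi_{g_n}(x)+y)-A(x)\big|\,d\mu(x)=0.$$
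\end{Def}

The constant sequence $g_n=f$ is resolved, with limit cocycle $A_0$.

\begin{Lem}\label{lemStage}
For each $0<\epsilon<\epsilon_0$ there is $\delta(\epsilon)>0$, depending only on $d$, $L$ and $\epsilon$, with the following property. Let $(g_n)$ be a resolved sequence with limit cocycle $A$. Assume that $\Delta(A)<\delta(\epsilon)$ and that $\|g_n-f\|_*\le\epsilon_0-\epsilon$ for all $n$. Then, for every large enough $n$, there is a resolved sequence $(g'_m)_{m\ge n}$ whose limit cocycle $A'$ satisfies $\Delta(A')\le0$, and such that
\begin{equation}\label{eqStage}
\|g'_m-g_n\|_*\le\epsilon,\qquad\|K_m*\mu_{g'_m}-K_n*\mu_{g_n}\|_{L^1}\le\epsilon\qquad\forall\,m\ge n.
\end{equation}
For the constant sequence $g_n=f$, the required size of $n$ does not depend on $\mu$.
\end{Lem}
\begin{proof}
We shall choose a small $\beta>0$, and then $\delta>0$, in terms of $d$, $L$ and $\epsilon$.

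\emph{The hypotheses of Theorem \ref{thmKey}.} Let $G:=\lim g_n\in\U$. By Lemma \ref{lemConj}, $\pi_{g_n}\to\pi_G$ uniformly, and $\pi_G$ embeds $\Lambda$ in the interior of $\mathcal N$. So there is a $C^\infty$ matrix field $B$, supported in $\mathcal N$, such that
$$|B|\le C,\qquad\int|B\circ\pi_G-AJ_A|\,d\mu<\delta.$$
Take $n_0=n$ large. For $v\in\V$ define $g^v:=g_n+Bv$. Since $|v|\le\beta r_n$, we have $\|Bv\|_*\le C\beta\le\epsilon$ for large $n$. Hence $g^v\in\U^1$.

Regard $H_v:=\pi_{g^v}$ as a random point on $(\Lambda,\mu)$. Lemma \ref{lemConj} gives \eqref{H1}, and also $\dist(H_v,\pi_{g_n})\le C\beta r_n\le r_n$. We can write
$$Dg^v(H_v)=A+AJ_A\,Dv(H_v)+R_v,$$
$$R_v:=\big(Dg_n(H_v)-A\big)+\big(B(H_v)-AJ_A\big)Dv(H_v)+\big((DB)v\big)(H_v).$$
The sequence $(g_n)$ is resolved and $B$ does not depend on $n$. So for large $n$ we have $|R_v|\le C$ and $\int|R_v|\,d\mu\le\delta$, uniformly in $v\in\V$. If $g_n=f$, we may choose $B$ within $\delta$ of the continuous field $A_0J_{A_0}$ at every point of $\Lambda$. In that case no requirement on $n$ involves $\mu$.

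By \eqref{eqRuelle}, Lemma \ref{lemVar} and the identity $J_A^2=I$,
$$0\le\Delta\big(Dg^v(H_v)\big)\le C\delta+\E\big[\dv v(H_v)+C|Dv(H_v)|^2\big].$$
This fixes $C_0$ in terms of $d$ and $L$. Choose $\beta\le\beta_0$ small enough for the inequalities above and for $C_1\sqrt\beta\le\epsilon$. Then choose $\delta$ with $C\delta\le\beta^4$. Now \eqref{H2} holds, and Theorem \ref{thmKey} provides fields $v_m$. The maps $g'_m:=g^{v_m}$ satisfy \eqref{eqStage}.

\emph{The limit measure is absolutely continuous.} The maps $g'_m$ converge uniformly to the bi-Lipschitz homeomorphism $G':=g_n+Bv_\infty$, and $H_\infty=\pi_{G'}$. The measures $(K_m*\mu_{g'_m})\Leb$ converge weak$^*$ to $\mu_{G'}$. By \eqref{eqStage} and the lower semicontinuity of the total variation norm, the singular part of $\mu_{G'}$ has mass at most $\epsilon<1$. Since $G'$ is bi-Lipschitz, the absolutely continuous part is invariant. By ergodicity, $\mu_{G'}\ll\Leb$. Theorem \ref{thmNec} now shows that $A':=DG'\circ\pi_{G'}$ is admissible and that $\Delta(A')\le0$.

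\emph{The new sequence is resolved.} Fix a unit vector $y$. The law of $H_\infty$ has an $L^1$ density, so its total variation distance to the law of $H_\infty+r_my$ tends to $0$. By Theorem \ref{thmKey} \textsc{c)}, the function $r_m^{-1}|v_\infty-v_m|$ therefore tends to $0$ in probability at both points. By Rademacher's theorem,
$$r_m^{-1}\big(v_m(H_\infty+r_my)-v_m(H_\infty)\big)\to Dv_\infty(H_\infty)\,y\quad\text{in probability.}$$
The segment involved lies in the ball of radius $2r_m$ about $H_m$, where the oscillation of $Dv_m$ tends to $0$ in probability. Letting $y$ run over a basis, we conclude that
$$\sup_{|y|\le r_m}|Dv_m(H_m+y)-Dv_\infty(H_\infty)|\to0$$
in probability, and hence in mean. Finally,
$$Dg'_m=Dg_n+(DB)v_m+B\,Dv_m,$$
where $Dg_n$, $B$ and $DB$ are continuous and $v_m\to v_\infty$ uniformly. So $(g'_m)$ is resolved, with limit cocycle $A'$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmQuant}]
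We may assume that $\epsilon<\epsilon_0$ and $t_0<\epsilon$. Put $\epsilon_j:=2^{-j}\epsilon$ for $j\ge1$, and $\delta:=\delta(\epsilon_1)$. Let $n_*$ be the threshold in Lemma \ref{lemStage} for $\epsilon_1$ and the constant sequence.

Given $\mu$ and $n\ge n_*$, put $n_1:=n$ and $f_1:=f$. Apply Lemma \ref{lemStage} with $\epsilon_1$ to the constant sequence, at the index $n_1$. The resulting sequence has a limit cocycle of defect at most $0$. So the lemma applies to it with $\epsilon_2$, at some index $n_2>n_1$. Call $f_2$ its term of index $n_2$, and continue in this way. After $j$ applications all the terms lie within $\epsilon_1+\dots+\epsilon_j\le\epsilon_0-\epsilon_{j+1}$ of $f$, so the process never stops. We obtain indices $n_j\to\infty$ and maps $f_j\in\U^1$ with
$$\|f_{j+1}-f_j\|_*\le\epsilon_j,\qquad\|K_{n_{j+1}}*\mu_{f_{j+1}}-K_{n_j}*\mu_{f_j}\|_{L^1}\le\epsilon_j.$$
Thus $f_j$ converges in the $C^1$ topology to some $g\in\U^1$, which satisfies \textsc{a)}. The functions $K_{n_j}*\mu_{f_j}$ converge in $L^1$ to a function $\rho$ with $\|\rho-K_n*\mu\|_{L^1}\le\epsilon$. As measures, they converge weak$^*$ to $\mu_g$, by Lemma \ref{lemConj}. Hence $\mu_g=\rho\Leb$.
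\end{proof}

\noindent\textsc{Theorem \ref{thmChar}, sufficient condition:} \emph{If $\Delta(f,\mu)=0$, then $\mu_g\ll\Leb$ for diffeomorphisms $g$ arbitrarily $C^1$-close to $f$.}

\begin{proof}
In this case Theorem \ref{thmQuant} applies for every $\epsilon>0$.
\end{proof}

\section{Realization of ergodic transformations}\label{secReal}

Fix an ergodic transformation $T$ with entropy $0<h<\infty$. By Theorem \ref{thmQuant}, it remains to find copies of $T$ with small defect. These copies may be singular.

\subsection{Previous known results}

We shall use the following three facts.

\medskip\noindent\textsc{Krieger's embedding theorem} \cite[Theorem 28.1]{DGS}. \emph{A mixing subshift of finite type carries an isomorphic copy of every aperiodic ergodic transformation whose entropy is less than the topological entropy of the subshift.}

\medskip\noindent\textsc{Markov partitions} \cite{Bowen}. \emph{A mixing Anosov diffeomorphism $f$ is a factor of a mixing subshift of finite type with the same topological entropy. There are closed nowhere dense sets $\partial^s$ and $\partial^u$, with $f(\partial^s)\subset\partial^s$ and $f^{-1}(\partial^u)\subset\partial^u$, such that every point whose orbit avoids $\partial:=\partial^s\cup\partial^u$ has a single preimage.}

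\medskip\noindent\textsc{Flexibility of exponents} \cite[Theorem 1.5 and Corollary 1.6]{BKR}. \emph{Every list $\xi$ of nonzero numbers $\xi_1>\dots>\xi_d$ with sum $0$ is the Lyapunov spectrum of a volume preserving Anosov $C^\infty$-diffeomorphism of $\T^d$ with a dominated splitting into lines. For $0<t<1$, a path of such diffeomorphisms joins it to one with spectrum $t\xi$.}

\medskip
We need a standard local form of Krieger's theorem, and include its proof.

\begin{Lem}\label{lemEmbed}
Let $\Sigma$ be a mixing subshift of finite type, and let $\nu$ be an ergodic measure on $\Sigma$ with entropy $h<h_{\rm top}(\Sigma)$. Then every open weak$^*$ neighborhood $\mathcal O$ of $\nu$ contains an invariant measure isomorphic to $T$.
\end{Lem}
\begin{proof}
Present $\Sigma$ by a graph and fix a vertex. By mixing, there is $q$ such that every admissible word can be completed to a loop at that vertex by adding $q$ symbols on the left and, at will, $q$ or $q+1$ symbols on the right.

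Fix a small $t>0$, and let $N$ be large. By the theorems of Birkhoff and Shannon--McMillan, there are $e^{((1-t)h-o(1))N}$ words of length $\lfloor(1-t)N\rfloor$ whose empirical distributions tend uniformly to $\nu$. Complete such a word to a loop, and follow it by the completion of an arbitrary admissible word of length $\lceil tN\rceil$. This produces at least
$$\exp\big(N((1-t)h+t\,h_{\rm top}(\Sigma)-o(1))\big)$$
loops of length $N+4q$. Add one loop of length $N+4q+1$ built in the same way.

The concatenations of these loops form a subshift $Z\subset\Sigma$. It is mixing because the two lengths are coprime. For small $t$ and then large $N$, we have $h_{\rm top}(Z)>h$ and all the invariant measures of $Z$ lie in $\mathcal O$.

Let $Z_R$ consist of the sequences whose words of length $R$ all occur in $Z$. These are mixing subshifts of finite type that decrease to $Z$. For large $R$, we have $Z_R\subset\Sigma$ and all the invariant measures of $Z_R$ lie in $\mathcal O$. Apply Krieger's theorem to $Z_R$.
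\end{proof}

\subsection{End of the proof of Theorem \ref{thmReal}}

\begin{proof}[Proof of parts \textsc{a)} and \textsc{b)}]
First, a map $f$ as in part \textsc{b)} exists. Take a list $\xi$ whose positive entries add up to $2h$, and apply flexibility with $t=1/2$. The resulting map $f$ has $h_{\Leb}(f)=h$, by Pesin's formula. By structural stability along the path, $h_{\rm top}(f)\ge2h$.

Now let $f$ be any map as in part \textsc{b)}. It is mixing, $\Leb$ is ergodic, and $\Delta(f,\Leb)=0$. Fix a Markov partition. An ergodic measure gives mass $0$ or $1$ to each of $\partial^s$ and $\partial^u$. So $\Leb(\partial)=0$, and $\Leb$ lifts to an ergodic measure $\nu$ of entropy $h$ on the subshift. Since $\partial$ is closed, the projection of any ergodic measure near $\nu$ gives $\partial$ mass less than $1$, hence mass $0$. For such a measure the projection is an isomorphism. By Lemma \ref{lemEmbed}, there are $f$-invariant measures $\mu_j\to\Leb$, all isomorphic to $T$.

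These measures have entropy $h$, and $\sum_i|\chi_i|$ is the integral of a fixed continuous function. Hence $\Delta(f,\mu_j)\to0$. Let $\epsilon>0$ be so small that all maps within $C^1$-distance $\epsilon$ of $f$ are Anosov. Take $\delta$ and $n_*$ from Theorem \ref{thmQuant} for $\Lambda=\T^d$. For large $j$,
$$\Delta(f,\mu_j)<\delta,\qquad\|K_{n_*}*\mu_j-1\|_{L^1}<\epsilon.$$
Theorem \ref{thmQuant} gives an Anosov diffeomorphism $g$, within $\epsilon$ of $f$, for which the continuation of $\mu_j$ is $\rho\Leb$ with $\|\rho-1\|_{L^1}<2\epsilon$. This system is isomorphic to $(f,\mu_j)$, and hence to $T$.
\end{proof}

\begin{proof}[Proof of part \textsc{c)}]
Choose $q$ with $(d-1)\log q>h$, and a positive probability vector $(s_1,\dots,s_q)$ of entropy $h/(d-1)$. For $a\in\mathcal A:=\{1,\dots,q\}^{d-1}$ put $s(a):=s_{a_1}\cdots s_{a_{d-1}}$. The Bernoulli measure $\nu$ with weights $s(a)$ has entropy $h<\log\#\mathcal A$.

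Divide $[0,1]$ into intervals of lengths $s(a)$, and divide $[0,1]^{d-1}$ into boxes with sides $s_{a_1},\dots,s_{a_{d-1}}$. Shrink each of them about its centre by a factor $1-t$, where $0<t<1/2$, and call the results $I_a$ and $Q_a$. Map $I_a\times[0,1]^{d-1}$ onto $[0,1]\times Q_a$ by the affine map with linear part
$$\operatorname{diag}\Big(\frac1{(1-t)s(a)},\ (1-t)s_{a_1},\ \dots,\ (1-t)s_{a_{d-1}}\Big).$$
The domains are pairwise disjoint, and so are the images. The maps preserve orientation and $d\ge2$. By the disc theorem they extend to a $C^\infty$ diffeomorphism of $\R^d$ with compact support. After conjugation by a homothety, regard it as a diffeomorphism $f$ of $\T^d$ supported in a ball of radius $1/10$.

This map has a horseshoe $\Lambda$ conjugate to the full shift on $\mathcal A$. It is $L$-hyperbolic with $L$ independent of $t$, and
$$\Delta(f,\nu)=-d\log(1-t).$$
Take $\delta$ from Theorem \ref{thmQuant} for a fixed $\epsilon<\min\{\epsilon_0,1/10\}$. Then choose $t$ with $\Delta(f,\nu)<\delta$. By Lemma \ref{lemEmbed}, the horseshoe carries a copy $\mu$ of $T$ with $\Delta(f,\mu)<\delta$.

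Theorem \ref{thmQuant} gives a $C^1$-diffeomorphism $g$, supported in a ball of radius $1/5$, with $\mu_g\ll\Leb$. The measure $\mu_g$ is carried by the horseshoe $\pi_g(\Lambda)$. Transfer $g$ to a chart of the given manifold and extend it by the identity.
\end{proof}

\begin{thebibliography}{ABPST}

\bibitem[ABPST]{ABPST} B. Acciaio, M. Beiglb\"ock, F. Penkner, W. Schachermayer and J. Temme, \emph{A trajectorial interpretation of Doob's martingale inequalities}, Ann. Appl. Probab. 23 (2013).

\bibitem[AM]{AM} G. Alberti and A. Marchese, \emph{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. 26 (2016).

\bibitem[AK]{AK} D. V. Anosov and A. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

\bibitem[Ba]{Barron} A. R. Barron, \emph{Entropy and the central limit theorem}, Ann. Probab. 14 (1986).

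\bibitem[BKR]{BKR} J. Bochi, A. Katok and F. Rodriguez Hertz, \emph{Flexibility of Lyapunov exponents}, Ergodic Theory Dynam. Systems 42 (2022); arXiv:1908.07891.

\bibitem[Bo1]{BowenFat} R. Bowen, \emph{A horseshoe with positive measure}, Invent. Math. 29 (1975).

\bibitem[Bo2]{Bowen} R. Bowen, \emph{Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[CCE]{CCE} E. Catsigeras, M. Cerminara and H. Enrich, \emph{Weak pseudo-physical measures and Pesin's entropy formula for Anosov $C^1$-diffeomorphisms}, Contemp. Math. 698 (2017).

\bibitem[DGS]{DGS} M. Denker, C. Grillenberger and K. Sigmund, \emph{Ergodic Theory on Compact Spaces}, Lecture Notes in Math. 527, Springer, 1976.

\bibitem[DR]{DPR} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016).

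\bibitem[DGT]{DGT} N. Ding, S. Gan and Y. Tong, \emph{SRB measures for $C^{1+\mathrm{Dini}}$ diffeomorphisms}, arXiv:2607.13530.

\bibitem[FK]{FK} B. Fayad and A. Katok, \emph{Constructions in elliptic dynamics}, Ergodic Theory Dynam. Systems 24 (2004).

\bibitem[FW]{FW} M. Foreman and B. Weiss, \emph{Measure preserving diffeomorphisms of the torus are unclassifiable}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Ka]{Katok} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[Ko]{Kos} Z. Kosloff, \emph{Conservative Anosov diffeomorphisms of the two torus without an absolutely continuous invariant measure}, arXiv:1410.7707.

\bibitem[Le]{Led} F. Ledrappier, \emph{Propri\'et\'es ergodiques des mesures de Sina\"{\i}}, Publ. Math. IH\'ES 59 (1984).

\bibitem[LY]{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms, I and II}, Ann. of Math. 122 (1985).

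\bibitem[LT]{LT} D. Lind and J.-P. Thouvenot, \emph{Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations}, Math. Systems Theory 11 (1977/78).

\bibitem[Ma]{Mane} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem[Op]{OAI} OpenAI, \emph{A zero-entropy system without a smooth positive-volume model}, preprint, September 2026, github.com/openai/math.

\bibitem[Or]{Orn} D. Ornstein, \emph{An example of a Kolmogorov automorphism that is not a Bernoulli shift}, Adv. Math. 10 (1973).

\bibitem[Pe]{Pesin} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).

\bibitem[Qu]{Quas} A. Quas, \emph{A $C^1$ expanding map of the circle which is not weak-mixing}, Israel J. Math. 93 (1996).

\bibitem[QS]{QS} A. Quas and T. Soo, \emph{Ergodic universality of some topological dynamical systems}, Trans. Amer. Math. Soc. 368 (2016); arXiv:1208.3501.

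\bibitem[RY]{RY} C. Robinson and L.-S. Young, \emph{Nonabsolutely continuous foliations for an Anosov diffeomorphism}, Invent. Math. 61 (1980).

\bibitem[Ru]{Ruelle} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978).

\bibitem[ST]{ST} W. Sun and X. Tian, \emph{Dominated splitting and Pesin's entropy formula}, Discrete Contin. Dyn. Syst. 32 (2012).

\end{thebibliography}

\end{document}
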